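# A short proof that cycles plus $K_4$'s are 4-colourable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be obtained from a graph $H$ of maximum degree at most 2 by gluing in vertex-disjoint copies of $K_4$. McDonald and Puleo proved that $\chi(G)\le4$ if $H$ has at most one odd cycle of length exceeding 3, or at most three triangles. We give a short, self-contained proof that needs neither hypothesis. A weighted count of colourings modulo 5 does not depend, up to sign, on where the $K_4$'s are placed, and for one placement it is easy to compute.

## 1. Introduction

Graphs are finite and simple. To *glue vertex-disjoint copies of $K_k$* into $H$ is to choose disjoint $k$-subsets of $V(H)$ and add all missing edges inside each of them.

**Theorem 1.** *Let $\Delta(H)\le 2$, and let $G$ be obtained from $H$ by gluing in vertex-disjoint copies of $K_4$. Then $\chi(G)\le 4$.*

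This is the case $\Delta=2$ of the Strong Colouring Conjecture, which says that gluing disjoint copies of $K_{2\Delta}$ into a graph of maximum degree $\Delta\ge1$ gives a $2\Delta$-colourable graph.

**Previous results.** Haxell [7] proved that five colours suffice in Theorem 1. Pei (see [10]) proved the theorem for triangle-free $H$. McDonald and Puleo [10, Theorem 1.2] proved it when $H$ has at most one odd cycle of length exceeding 3, or at most three triangles. Their two cases have separate proofs.

- The first uses the Hajnal–Szemerédi theorem, a two-stage extremal choice of a transversal of the odd cycles, and a random 2-colouring.
- The second uses two theorems of Haxell on independent transversals, an algorithm for merging transversals, and the cycle-plus-triangles theorem of Fleischner and Stiebitz [5].

Dalal, McDonald and Shan [4] record these as the only known cases, and Haxell posed the general case as an open problem in 2025 [2, Problem 3.1].

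There is, however, a topological route to the general case. Hell [9, Theorem 3] showed that a Tverberg partition into five parts can be required to separate the ends of every edge of a given disjoint union of paths and cycles. Add isolated vertices and cliques so that the $K_4$'s cover $H$. Place each $K_4$ at its own vertex of a simplex, and one extra point at the barycentre. Every Tverberg partition then consists of the extra point and four transversals of the $K_4$'s, so Theorem 1 follows. This route rests on Volovikov's Borsuk–Ulam-type lemma and on connectivity estimates obtained from the nerve theorem.

**What is new.** We give an elementary proof of Theorem 1, and hence of the McDonald–Puleo theorem at full strength. It consists of one lemma (Section 2) and one computation (Section 3). It treats all cycle lengths together and uses nothing beyond basic properties of determinants. The appendix, which is not needed for Theorem 1, uses the same lemma to prove the Strong Colouring Conjecture whenever $2\Delta+1$ is prime.

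**Sources of the ideas.** We encode colourings by products of differences, as in Alon and Tarsi [1]. Signed counting modulo $p$ with $p-1$ colours is suggested by Glynn's theorem on Latin squares [6]. Evaluating a count modulo $p$ at one convenient configuration is a familiar method in Tverberg theory [3].

## 2. The position of the cliques does not matter

Let $p$ be an odd prime, $k=p-1$ and $\mathbb F=\mathbb Z/p\mathbb Z$. Theorem 1 needs only $p=5$ and $k=4$.

Let $U$ be a finite set whose size is divisible by $k$. A *blocking* $\pi$ is a partition of $U$ into ordered $k$-tuples, called *blocks*. A vector $x\in\mathbb F^U$ is *rainbow* for $\pi$ if its values on each block form a permutation of $(1,\dots,k)$. In that case let $\operatorname{sgn}_\pi(x)$ be the product of the signs of these permutations. For $f:\mathbb F^U\to\mathbb F$ put
$$
S_\pi(f)=\sum_{x\text{ rainbow for }\pi}\operatorname{sgn}_\pi(x)\,f(x).
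$$

Write $(\tau f)(x)=f(x+\mathbf 1)$, where $\mathbf 1$ is the all-ones vector. Call $f$ *invariant* if $\tau f=f$. Call $f$ *balanced* if it sums to zero whenever one coordinate runs through $\mathbb F$ and the others are fixed.

**Lemma 2.** *If $f$ is balanced and invariant, then $S_{\pi'}(f)=\pm S_\pi(f)$ for any two blockings $\pi,\pi'$.*

*Proof.* Write $S=S_\pi$, and let $\delta_a:\mathbb F\to\mathbb F$ be the indicator function of $a$. We first show that
$$
S(\tau h)=S(h)\qquad\text{for every balanced }h. \tag{1}
$$
Expanding in one coordinate at a time gives
$$
h(x)=\sum_{a\in(\mathbb F\setminus\{0\})^U}h(a)\prod_{v\in U}(\delta_{a_v}-\delta_0)(x_v).
$$
By linearity we may therefore assume that $h=\prod_v h_v(x_v)$, where each $h_v$ sums to zero. Then $S(h)$ is the product, over the blocks $B$, of the determinants $\det(c_1,\dots,c_k)$ with columns $c_t=(h_v(t))_{v\in B}$. Replacing $h$ by $\tau h$ turns such a determinant into $\det(c_2,\dots,c_k,c_0)$. Since $c_0=-(c_1+\dots+c_k)$ and $k$ is even,
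$$
\det(c_2,\dots,c_k,c_0)=-\det(c_2,\dots,c_k,c_1)=\det(c_1,\dots,c_k).
$$
This proves (1).

Transpositions generate all permutations, so we may assume that $\pi'$ arises from $\pi$ by exchanging two elements $u,v$. Write $f=f(x_u,x_v,z)$, where $z$ lists the other coordinates, and put
$$
g(x_u,x_v,z)=f(x_u,x_v,z)+f(x_v,x_u,z).
$$
Then $S_\pi(f)+S_{\pi'}(f)=S(g)$, so it suffices to show that $S(g)=0$. Note that $g$ is balanced, invariant, and symmetric in $x_u,x_v$.

For each two-element subset $\{a,b\}$ of $\mathbb F$, define the balanced function
$$
g_{\{a,b\}}(x_u,x_v,z)=-(\delta_a-\delta_b)(x_u)\cdot(\delta_a-\delta_b)(x_v)\cdot g(a,b,z).
$$
We have $g=\sum_{\{a,b\}}g_{\{a,b\}}$. Indeed, if $x_u\ne x_v$, only the pair $\{x_u,x_v\}$ contributes, and it contributes $g(x_u,x_v,z)$. Both sides are balanced, so they also agree when $x_u=x_v$.

Since $g$ is invariant, $\tau g_{\{a,b\}}=g_{\{a-1,b-1\}}$. By (1), the value $S(g_{\{a,b\}})$ is therefore the same for all translates of $\{a,b\}$. As $p$ is odd, each pair has exactly $p$ translates, and together they contribute $0$ in $\mathbb F$. Hence $S(g)=0$. ∎

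**Corollary 3.** *Let $H$ be a graph with $V(H)\subseteq U$. Let $f$ be an invariant polynomial over $\mathbb F$, of degree at most $p-2$ in each variable, that is divisible by $x_u-x_v$ for every edge $uv$ of $H$. If $S_\pi(f)\neq0$ for some blocking $\pi$, then every graph $G$ obtained from $H$ by gluing in vertex-disjoint copies of $K_k$ is $k$-colourable.*

*Proof.* Since $\sum_{t\in\mathbb F}t^j=0$ for $0\le j\le p-2$, the polynomial $f$ is balanced. Extend the glued cliques to a blocking $\pi'$ of $U$. By Lemma 2, $S_{\pi'}(f)\ne0$, so $f(x)\ne0$ for some $x$ that is rainbow for $\pi'$. This $x$ takes values in $\{1,\dots,k\}$, is injective on each glued clique, and has $x_u\neq x_v$ for every edge $uv$ of $H$. ∎

## 3. Proof of Theorem 1

Take $p=5$. By closing each path component into a cycle with two new vertices, we may assume that $H$ is a disjoint union of cycles. We use the same letter for a vertex and its variable.

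**The blocks.** Partition the vertices of each cycle into consecutive paths of two or three vertices. Add new vertices to make each such path into a block $(a,b,c,d)$, and attach a polynomial $q$ to it, as follows.

| path | new vertices | $q$ |
|---|---|---|
| $a\,b$ | $c,\ d$ | $(b-a)^2(c-d)^3$ |
| $a\,c\,b$ | $d$ | $(c-a)(c-b)(d-a)(d-b)(d-c)$ |

These blocks form a blocking $\pi$ of a set $U\supseteq V(H)$.

Let $S$ denote the signed sum over the 24 rainbow assignments of a single block. In both cases $S((b-a)q)=288$:

- In the first case $(b-a)q=(b-a)^3(c-d)^3$. The signed terms are unchanged by exchanging $a$ with $b$, or $c$ with $d$, or $(a,b)$ with $(c,d)$. They thus fall into three classes of eight, represented by $(1,2,3,4)$, $(1,3,2,4)$ and $(1,4,2,3)$. The sum is $8(-1+64-27)=288$.
- In the second case $(b-a)q$ is the Vandermonde product. Each of the 24 signed terms equals its value at $(1,2,3,4)$, which is 12.

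In both cases $q$ is symmetric in $a,b$, while exchanging $a$ and $b$ changes the sign of $S$. Hence
$$
S(q)=0,\qquad S(bq)=S(-aq)=144=-1\quad\text{in }\mathbb F. \tag{2}
$$

**The polynomial.** Let a cycle $C$ be cut into $r$ paths. Number them in cyclic order, with the $i$th running from $a_i$ to $b_i$ and carrying the polynomial $q_i$. With $a_{r+1}=a_1$, put
$$
f_C=\prod_{i=1}^r q_i\cdot\prod_{i=1}^r(b_i-a_{i+1}),\qquad f=\prod_C f_C .
$$
The polynomial $f$ is a product of differences, so it is invariant. It has degree 3 in each variable, and it contains a factor for every edge of $H$.

**The count.** Expand $f_C$ by choosing $b_i$ or $-a_{i+1}$ from each factor $b_i-a_{i+1}$. The signed sum of each resulting term factors over the blocks of $C$.

If both kinds of choice occur, then somewhere around the cycle a choice $b_{i-1}$ is followed by a choice $-a_{i+1}$. The $i$th block then contributes $S(q_i)=0$. So only two terms survive, and by (2) the signed sum of $f_C$ is
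$$
\prod_{i=1}^r S(b_iq_i)+\prod_{i=1}^r S(-a_iq_i)=2(-1)^r .
$$
If $H$ has $m$ cycles, it follows that $S_\pi(f)=\pm2^m$, which is nonzero modulo 5. By Corollary 3, $\chi(G)\le4$. ∎

## Appendix. Higher degrees

**Theorem 4.** *Let $p$ be an odd prime, and suppose that $\deg_H u+\deg_H v<p$ for every edge $uv$ of $H$. Then gluing vertex-disjoint copies of $K_{p-1}$ into $H$ gives a $(p-1)$-colourable graph.*

Thus the Strong Colouring Conjecture holds when $2\Delta+1$ is prime. By the prime number theorem, it holds in general with $2\Delta$ replaced by $(2+o(1))\Delta$. The best earlier general bounds we know are Haxell's $3\Delta-1$ [7] and $(11/4+o(1))\Delta$ [8].

We keep the notation of Section 2. Orient the edges of $H$ and let $P_H(t)=\prod_{uv\in E(H)}(t_u-t_v)$. Let $R_H$ be the space of polynomials over $\mathbb F$ of degree at most $\deg_H v$ in each variable $t_v$. The operator $\tau$ acts on $R_H$ by adding 1 to every variable.

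**Lemma 5.** *Under the hypothesis of Theorem 4, there is a linear map $\lambda:R_H\to\mathbb F$ with $\lambda\circ\tau=\lambda$ and $\lambda(P_H)=1$.*

*Proof.* Use induction on the number of edges. If there are none, then $R_H=\mathbb F$ and $P_H=1$. Otherwise take an edge $uv$, and write $s=t_u$, $t=t_v$, $m=\deg_H u$ and $n=\deg_H v$.

Let $L$ be the span of the polynomials $(s+c)^m(t+c)^n$, $c\in\mathbb F$. Then $\tau L=L$, and expanding in powers of $c$ shows that $\dim L\le m+n+1$. The image of $L$ under the substitution $s=t$ contains $t^{m+n}$ and its iterated finite differences. These have every degree from $m+n$ down to 0, because $m+n<p$. So the substitution maps $L$ bijectively onto the polynomials in $t$ of degree at most $m+n$.

Consequently every $h(s,t)$ of degrees at most $(m,n)$ can be written uniquely as
$$
h=(s-t)h'+\ell,\qquad \ell\in L,
$$
and $h'$ has degrees at most $(m-1,n-1)$. By uniqueness, $h\mapsto h'$ is linear and commutes with $\tau$. Applied coefficientwise in the other variables, it gives a linear map $R_H\to R_{H-uv}$ that commutes with $\tau$ and sends $P_H$ to $P_{H-uv}$. Compose it with the map given by induction for $H-uv$. ∎

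*Proof of Theorem 4.* Write $D(z_1,\dots,z_n)=\prod_{i<j}(z_j-z_i)$. Each vertex $v$ has degree $d\le k-1$. Give it its own block, with variables $(x_v,y_1,\dots,y_{k-1})$, where the $y_j$ are new for each $v$. Let $\pi$ be the resulting blocking, and put
$$
w_v=D(y_1,\dots,y_{k-1})\prod_{j\le d}(y_j-t_v)\prod_{j>d}(y_j-x_v).
$$
At a rainbow assignment of this block, its sign times $w_v$ equals
$$
D(1,\dots,k)\prod_{j\le d}\frac{y_j-t_v}{y_j-x_v}.
$$
Group the $k!$ assignments into classes of size $d+1$ by cyclically shifting the values of $x_v,y_1,\dots,y_d$. For any polynomial $h$ of degree at most $d$, Lagrange interpolation in each class gives
$$
S\big(h(x_v)\,w_v\big)=\gamma_v\,h(t_v),\qquad \gamma_v=D(1,\dots,k)\,\frac{k!}{d+1}\ne0. \tag{3}
$$

Set $f=P_H(x)\,\lambda\big(\prod_v w_v\big)$, where $\lambda$ acts on the variables $t_v$. Then $f$ has degree at most $k-1$ in each variable. It is invariant, because adding 1 to all $x$- and $y$-variables affects $\prod_v w_v$ in the same way as subtracting 1 from all $t_v$, and $\lambda\circ\tau=\lambda$. Applying (3) to each monomial of $P_H(x)$ gives
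$$
S_\pi(f)=\lambda(P_H)\prod_v\gamma_v\ne0 .
$$
Corollary 3 completes the proof. ∎
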